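# Blackwell optimality and strict incentives in the repeated prisoner's dilemma with private monitoring

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove a folk theorem in uniformly strict pure strategies for the repeated prisoner's dilemma under private monitoring that is neither almost perfect nor almost public. Signals are binary and may be arbitrarily noisy. The players have a public randomization device but cannot communicate. The result holds for almost every monitoring structure close to conditional independence, and a single strategy profile is an equilibrium for all large discount factors and all nearby payoffs and monitoring structures. Under exact conditional independence, only perpetual defection has this property.

## 1. Introduction

Consider two players who repeat a prisoner's dilemma and observe only private noisy signals of each other's actions, see [16]. The folk theorem in this framework was developed first for accurate signals [23, 2, 22, 9], then for noisy signals which are conditionally independent or nearly so [18, 25], and finally for generic monitoring with sufficiently many signals [24].

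These constructions rest on exact indifference. A player randomizes with probabilities that make the opponent willing to randomize, and these probabilities must be recomputed whenever the discount factor, the payoffs or the monitoring change. Whether cooperation needs such fine tuning is a long-standing question, and much of the evidence suggests that it does. Matsushima [17] proved an anti-folk theorem for pure strategies under conditional independence; see [1, 20, 10] for other fragility results. More recently, Cavounidis, Ghosh, Hörner, Solan and Takahashi [5] studied the *Blackwell property* [4], which asks that one profile be an equilibrium for all large discount factors. They showed that under conditional independence it forces perpetual defection.

Positive results without indifference are available when monitoring is almost public [13, 14, 11, 15], or when the players communicate publicly [19]. Particular small automata have also been analysed for particular parameters [21, 6], and the role of correlated signals in short games is studied in [3, 13]. To our knowledge, it has remained open whether a folk theorem in strict equilibria can hold when signals are noisy and only weakly correlated, and there is no communication.

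In this paper we show that it can. Fix any informative, conditionally independent monitoring structure with binary signals, and any feasible, individually rational payoff. For almost every nearby monitoring structure, we approximate this payoff by a pure profile in which a deviation costs at least a fixed amount at every history reached in equilibrium. The same profile works for all large, possibly unequal, discount factors, and survives small changes of the payoffs and of the monitoring. The precise statements are Theorem 5.5 and Corollary 5.6. Thus an arbitrarily small generic correlation turns the anti-folk theorem into a folk theorem. The scope of the result is discussed in Remark 5.7.

The proof starts from two known ideas. The first is that of belief-free review blocks [22, 9, 8, 18]. The second is to reward a report by comparing it with a correlated signal, as in [7, 12]. Without communication, such a reward must be paid through an action of the opponent. That action needs a strict incentive of its own, and so on, which appears to require unbounded memory and vanishing margins. Our main step is to close this regress with three kinds of moves, called copies, tests and guesses. Each kind can be rewarded by a short procedure which uses only these three kinds and only recent data.

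Section 2 introduces the model and the assumptions. Section 3 constructs the review blocks, and Section 4 develops the scoring rules. In Section 5 we build the equilibrium and prove the main theorem. Section 6 contains examples, and Appendix A treats conditional independence.

## 2. Preliminaries

The players are $i\in\{1,2\}$, and $j$ always denotes the opponent of $i$. In each round, player $i$ chooses $a_i\in\{0,1\}$, where $1$ means cooperation. Listing his own action first, his expected stage payoff is
$$u_i(1,1)=1,\quad u_i(0,1)=1+g,\quad u_i(1,0)=-l,\quad u_i(0,0)=0,\qquad g,l>0 .$$
He then observes only a signal $y_i\in\{0,1\}$. The pair of signals has distribution $\pi(y_1,y_2\mid a)>0$. Such monitoring structures form an open subset of $\mathbb R^{12}$. Before each round, both players observe an independent uniform random variable, the *public device*. We write
$$q_i(a_i,a_j):=\mathbb P(y_i=1\mid a),\qquad p_i(a_i,a_j;y_j):=\mathbb P(y_i=1\mid a,y_j).$$

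### 2.1. Monitoring assumptions

We fix a reference structure $\pi^0$, with marginals $q_i^0$, and assume the following.

**(A.1)** (Conditional independence.) Under $\pi^0$, the signals $y_1,y_2$ are independent given the actions.

**(A.2)** (Informativeness.) We have $q_i^0(a,1)>q_i^0(a,0)$ for $i=1,2$ and $a=0,1$.

No lower bound is imposed on the differences in (A.2). We call $\pi$ *generic* if its twelve coordinates are algebraically independent over $\mathbb Q$. Almost every $\pi$ is generic. The four numbers $q_j(\cdot)$ and the eight numbers $p_i(\cdot\,;\cdot)$ generate the same field as $\pi$, so they are then algebraically independent as well. In particular, $p_i(a_i,a_j;1)\ne p_i(a_i,a_j;0)$.

### 2.2. Strict equilibria

Let $\sigma$ be a pure profile. A history of player $i$ is *consistent* if his own past actions agree with $\sigma_i$. By full support, these are the histories he can face in equilibrium.

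**Definition 2.1.** The profile $\sigma$ is *$\kappa$-strict* if, at every consistent history of each player $i$, every continuation strategy that begins with the action not prescribed by $\sigma_i$ lowers the conditional expectation of the continuation sum $\sum_{t\ge0}\delta_i^tu_i(a^t)$ by at least $\kappa$.

For $\kappa>0$ such a profile is a Nash equilibrium. Under full support it becomes a sequential equilibrium with the same outcome once behaviour after a player's own deviations is replaced by a best reply, see [23, 16].

For the rest of the construction, fix a feasible payoff $v$ with $v_1,v_2>0$, and a number $0<\epsilon\le\min(v_1,v_2)/5$. Choose a finite list of action profiles which contains $(1,1)$ at least three times and whose average payoff $w$ satisfies $|w_i-v_i|<\epsilon$. Set $\bar v_i:=w_i-2\epsilon$, so that $\bar v_i>2\epsilon$.

## 3. Review blocks

We say that $i$ *speaks* and $j$ *listens* in a round if $j$ is prescribed $0$ and $i$ is prescribed a bit computed from his history.

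A *block* has $n$ rounds. It consists of an opening round for each player, a number of repetitions of the list chosen above, and a closing round for each player. Let $a^{*t}$ denote the profile assigned to round $t$. In the opening and closing rounds of $i$ we put $a_i^{*t}=1$ and $a_j^{*t}=0$.

Player $i$ has a *state* $s_i\in\{0,1\}$ and plays $s_ia_i^{*t}$ in round $t$. His state is therefore his action in his opening round, which we denote by $t_i$. Set
$$I_i:=\{t:a_i^{*t}=1\},\qquad N_j:=\sum_{t\in I_i}y_j^t .$$
The next result is a version of the review construction of [18].

**Proposition 3.1.** *Assume (A.1) and (A.2). There exist $n$, $\gamma>0$ and a neighbourhood $\mathcal U$ of $\pi^0$ such that, for $\pi\in\mathcal U$, there are functions $x_i$ with $x_i(1,\cdot)<0<x_i(0,\cdot)$ and the following properties. Put*
$$R_i:=\sum_{t=1}^nu_i(a^t)+x_i(s_j,N_j).$$
*For either state $s_j$ and either order of the opening rounds:*

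1. *$\mathbb E R_i=n(\bar v_i+\epsilon s_j)$ in both states of player $i$.*
2. *Suppose that the actions of $i$ so far agree with a state. If he takes an action after which they agree with no state, then, whatever he does later, the conditional expectation of $R_i$ is at least $\gamma$ below that of completing the block in that state.*

*Proof.* Fix $i$ and $s=s_j$. First take $\pi=\pi^0$, and let $i$ play a fixed sequence $a$. Playing $1$ outside $I_i$ costs at least $\min(g,l)$ and does not affect $N_j$, so let $a$ be supported in $I_i$. Write $\|a\|$ for its Hamming distance to the nearer of $0$ and $a_i^*$.

The total stage payoff $U(a)$ and the function $\mu(a):=\mathbb E_aN_j-\mathbb E_0N_j$ are affine. Each coordinate lowers $U$ by $g$ or $l$, and raises $\mu$ by at least some $\Delta>0$. The number $\mu^*:=\mu(a_i^*)$ is of order $n$. Let $Z$ be the projection of $N_j-\mathbb E_0N_j$ onto $[-n^{2/3},\mu^*+n^{2/3}]$, and define
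$$\tilde x:=n(\bar v_i+\epsilon s)-U(0)+\frac{U(0)-U(a_i^*)}{\mu^*}Z-\frac{\beta}{\mu^*}Z(\mu^*-Z).$$
Then
$$U(a)+\mathbb E_a\tilde x=n(\bar v_i+\epsilon s)+\ell(a)-\frac{\beta}{\mu^*}\mu(a)\bigl(\mu^*-\mu(a)\bigr)+e(a).\tag{3.1}$$
Here $\ell$ is affine, has bounded coefficients, and vanishes at $0$ and $a_i^*$. Hence $|\ell(a)|\le C\|a\|$, with $C$ independent of $n$. For $s=0$ all rounds in $I_i$ are alike, so $\ell=0$.

The error $e(a)$ equals $\beta\operatorname{Var}_a(N_j)/\mu^*$ plus a projection error, which is $O(ne^{-2n^{1/3}})$ by Hoeffding's inequality. Thus $e$ is bounded, and it changes by $O(1/n)$ when one coordinate of $a$ changes.

We have $\mu(\mu^*-\mu)/\mu^*\ge\Delta\|a\|/2$. Take $\beta=\epsilon$ for $s=0$, and $\beta=2(C+1)/\Delta$ for $s=1$. The two middle terms on the right of (3.1) then sum to at most $-c\|a\|$, with $c>0$ independent of $n$. Let $x_i(s,N_j):=\tilde x+\alpha+\alpha'N_j/n$, where the bounded constants $\alpha,\alpha'$ cancel $e$ at $0$ and $a_i^*$. For large $n$, these two sequences give exactly $n(\bar v_i+\epsilon s)$, and every other sequence gives strictly less.

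For $s=1$ we have $U(a_i^*)=nw_i+O(1)$, so $x_i\le-\epsilon n+O(n^{2/3})$. For $s=0$ we have $x_i\ge n\bar v_i-\epsilon n/4-O(n^{2/3})$. This gives the required signs. Fix such an $n$.

By (A.1), the signals of $i$ carry no information on $N_j$ once the actions are given. So under $\pi^0$ property 2 holds for adaptive continuations as well. For $\pi$ near $\pi^0$, a small change of $\alpha,\alpha'$ restores property 1. Property 2 consists of finitely many strict inequalities and persists by continuity. ∎

## 4. Scoring rules for private information

For a round in which $j$ listens, put
$$\Delta_j:=q_j(0,1)-q_j(0,0),\qquad \xi_j(y):=\frac{2y-q_j(0,1)-q_j(0,0)}{\Delta_j}.$$
After shrinking $\mathcal U$, we have $\Delta_j>0$ and
$$\mathbb E[\xi_j(y_j)\mid a_i]=2a_i-1,\qquad (2a_i-1)\,\mathbb E[\xi_j(y_j)\mid a_i,y_i]\ge\tfrac12,\tag{4.1}$$
because the second expression equals $1$ at $\pi^0$. For generic $\pi$, the signal of $j$ also gives an unbiased estimate of the signal of $i$:
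$$\psi(a_i,a_j;y_j):=\frac{y_j-p_j(a_j,a_i;0)}{p_j(a_j,a_i;1)-p_j(a_j,a_i;0)},\qquad \mathbb E[\psi\mid a,y_i]=y_i .\tag{4.2}$$

### 4.1. Tests

A *test* of player $i$ consists of a set $S$ of past rounds, called its *source*, a non-constant function $f:\{0,1\}^S\to\{0,1\}$, reference actions $(\bar a_i^t)_{t\in S}$, and an event $A$. It produces an *outcome* $o$. We use two kinds.

- A *simple test* has $|S|\le2$, and $i$ was prescribed $0$ in these rounds. Here $\bar a_i^t=0$, the event $A$ is certain, and $o=f(y_i^S)$.
- A *review* $(s,S,\nu)$ concerns the last block. Here $s\in\{0,1\}$, $S\in\{I_j,\ I_j\cup\{t_i\}\}$ and $0\le\nu\le|S|$. We put $\bar a_i^t=sa_i^{*t}$ and $A=\{s_i=s\}$. The function $f$ equals $1-s$ if $\sum_{t\in S}y_i^t=\nu$, and $s$ otherwise. The outcome is $f(y_i^S)$ on $A$, and $s_i$ outside $A$.

Thus a review switches the state exactly when the state is $s$ and the count is $\nu$.

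Let $d=(a_j^t,y_j^t)_{t\in S}$ be the opponent's data. For reviews, we only consider actions that agree with a state. The *type* of $d$ is the multiset of triples $(\bar a_i^t,a_j^t,y_j^t)$, $t\in S$. Let $F$ be the multilinear extension of $f$, and set
$$b(d):=F\bigl((p_i(\bar a_i^t,a_j^t;y_j^t))_{t\in S}\bigr)\in(0,1).$$

**Proposition 4.1.** *The neighbourhood $\mathcal U$ can be chosen so that, for generic $\pi\in\mathcal U$, every test has a score $\Psi(d)$ with the following properties.*

1. *Fix the actions in $S$ and the signals $y_i^S$. If the $y_j^t$ are independent with parameters $p_j(a_j^t,a_i^t;y_i^t)$, then $(2o-1)\,\mathbb E\Psi\ge\frac14$. For a simple test, the left-hand side equals $\frac12$.*
2. *If $b(d)=b(d')$, then $\Psi(d)=\Psi(d')$. If moreover $F$ has degree $|S|$, then $d$ and $d'$ have the same type.*

*Proof.* The number $b(d)$ is the value of an integer polynomial at the eight numbers $p_i(\cdot\,;\cdot)$. By genericity, $b(d)=b(d')$ implies that the two polynomials coincide. If $F$ has degree $|S|$, their leading monomials show that the types coincide. Write $\psi_t:=\psi(\bar a_i^t,a_j^t;y_j^t)$.

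For a simple test, take $\Psi:=F((\psi_t)_t)-\frac12$. Property 1 follows from (4.2). For property 2, evaluate the polynomial identity at the eight numbers $\psi(\cdot\,;\cdot)$.

For a review, let $Q$ be the multilinear extension of $(\sum_ty^t-\nu)^2$, and take
$$\Psi:=(1-2s)\Bigl(\tfrac12-Q((\psi_t)_t)\Bigr)+\varsigma\,2^{-|S|-2}\prod_{t\in S}(1+\psi_t),$$
where $\varsigma=\pm1$ depends on $s_j$ and is chosen below. By multilinearity, $\mathbb E\Psi$ is obtained by replacing each $\psi_t$ with $z_t:=\mathbb E\psi_t$.

On $A$ we have $z_t=y_i^t$. The first term then has sign $2o-1$ and modulus at least $\frac12$, while the second has modulus at most $\frac14$.

Outside $A$, the action of $i$ differs from the reference action exactly on $S\cap I_i$, which has at least three elements. In these rounds
$$z_t=\frac{p_j(a_j^t,a_i^t;y_i^t)-p_j(a_j^t,\bar a_i^t;0)}{p_j(a_j^t,\bar a_i^t;1)-p_j(a_j^t,\bar a_i^t;0)} .$$
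As $\pi\to\pi^0$, the denominator tends to zero by (A.1). By (A.2), the numerator has a non-zero limit, which does not depend on $y_i^t$. So $|z_t|\to\infty$, and the sign of $1+z_t$ does not depend on $y_i^t$. In the remaining rounds, $1+z_t\in\{1,2\}$. Since $Q$ is multilinear of degree two, the product dominates when $\mathcal U$ is small. We choose $\varsigma$ to give it the sign $2s_i-1$.

Finally, the leading coefficient of $F$ is $\pm\binom{|S|}{\nu}\ne0$. Hence $b(d)$ determines the type, and with it $s_j$. Since $\Psi$ is symmetric in the $\psi_t$, property 2 follows. ∎

From now on we fix a generic $\pi\in\mathcal U$.

### 4.2. Announcements and guesses

Player $i$ *announces* a test by playing its outcome in $m$ consecutive rounds while $j$ listens. If $j$ receives $r$ signals equal to $1$ in these rounds, define $\hat b(d,r)$ by
$$\operatorname{logit}\hat b(d,r)=\operatorname{logit}b(d)+r\ln\frac{q_j(0,1)}{q_j(0,0)}+(m-r)\ln\frac{1-q_j(0,1)}{1-q_j(0,0)} .$$
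This is Bayes' formula for $o=1$ with prior $b(d)$. Let $\Xi$ be the sum of $\xi_j(y_j^t)$ over the announcement. It is a function of $r$.

**Proposition 4.2.** *The value $\hat b(d,r)$ determines $r$ and $b(d)$. Distinct values of $\operatorname{logit}\hat b$ differ by at least a constant $2\gamma_0>0$, which depends neither on the test nor on $m$.*

*Proof.* A difference of two values has the form
$$\operatorname{logit}b(d)-\operatorname{logit}b(d')+(r-r')\Lambda,\qquad \Lambda:=\operatorname{logit}q_j(0,1)-\operatorname{logit}q_j(0,0).$$
By genericity, $e^\Lambda$ is transcendental over the field generated by the numbers $p_i$. So the difference vanishes only if $r=r'$ and $b(d)=b(d')$. Up to relabelling of rounds there are finitely many tests and data. All differences therefore lie in a fixed finite union of translates of $\Lambda\mathbb Z$. ∎

A *guess* of $j$ is a bit $\mathbf 1\{\hat b>\theta\}$ or $\mathbf 1\{\hat b<\theta\}$, where $\operatorname{logit}\theta$ lies midway between two consecutive values of $\operatorname{logit}\hat b$.

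Let $\Phi$ be any function of $\hat b$, and let $\lambda>0$ be small. For every upward jump of $\Phi$ of size $h$, let the device select the corresponding guess $\mathbf 1\{\hat b>\theta\}$ with probability $\lambda h$. For downward jumps use $\mathbf 1\{\hat b<\theta\}$. With the remaining probability, omit the round and count the bit as $0$. The expected bit is then
$$\lambda\Phi+\text{const}.\tag{4.3}$$
We say that this lottery *pays* $\Phi$. In the same way, a lottery over simple tests pays any function $\Phi$ of two signals received as a listener: use the tests $\mathbf 1\{\Phi>\theta\}$, with $\theta$ between consecutive values of $\Phi$. We always take $\lambda$ so small that
$$(1+g)\lambda(\max\Phi-\min\Phi)<\tfrac12\min(g,l).\tag{4.4}$$

## 5. Strict equilibria and the Blackwell property

### 5.1. The strategies

The construction uses integers $m,M,K$ and a number $\eta>0$, chosen in this order. The device alone decides which procedure is in force, so the schedule does not depend on play. There are two kinds of procedures, called talks and epochs.

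**Talks.** A talk is a finite sequence of rounds, in each of which one player speaks. After a round of a talk in which $i$ speaks, the device abandons the talk with probability $\rho_i$ and starts an epoch that *compensates* this round. A talk that ends without interruption is followed by a *reset*, which starts an epoch that compensates nothing. The game begins with a reset.

**Epochs.** An epoch consists of two idle rounds, in which both players are prescribed $0$, then $K$ blocks, and then a *final talk*.

In the first block, player 1 opens first. The opening bit of $i$ is his signal in the $i$th idle round or its complement, according to a fair public coin tossed after the idle rounds. There is one exception: if the epoch compensates a round in which $j$ spoke, the opening bit of $i$ is his signal in that round. All these bits are simple tests.

After each block, the device selects one review of one player, or none, with probabilities given in Proposition 5.2. If a review of $j$ is selected, then $i$ first *copies*, that is, repeats, his closing action, and then $j$ plays the outcome of the review. If none is selected, players 1 and 2 copy their closing actions in turn.

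These two rounds are the opening rounds of the next block. After block $K$ they are instead the first two rounds of the final talk. That talk has $2M$ rounds, and the players continue to alternate, each copying his own previous bit.

**Decisions and audits.** A *decision* is the speaker's move in an opening round or in a round of a talk, except for the announcement rounds that belong to the audits (b) and (c) below. Every decision is a copy, a test or a guess.

Let $H$ exceed the length of every talk. After a decision, the device abandons the current procedure and starts an *audit* with probability $\eta^h$. Here $h$ is the position of the round in its talk, and $h=H$ for opening rounds. Audit and compensation are mutually exclusive.

An audit is itself a talk, so its rounds can be compensated and its decisions audited. For a decision of $i$ in round $t'$, we define the audit together with a variable $D$.

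**(a) Copy of round $t$.** Put $D:=\xi_j(y_j^t)$. Player $j$ plays a simple test, drawn from a lottery that pays $\xi_j(y_j^t)\xi_j(y_j^{t'})$.

**(b) Test.** Put $D:=\Psi(d)$. Player $i$ plays the outcome in $m-1$ further rounds, which together with $t'$ form an announcement. Then $j$ makes a guess, drawn from a lottery that pays $\Psi(d)\Xi$.

**(c) Guess about a test of $j$.** Put $D:=\pm\mathbf 1_A(o-\theta)$, with the plus sign for the guess $\mathbf 1\{\hat b>\theta\}$. Since $o$ is constant outside $A$, we can write
$$D=\alpha_0+\alpha_1(2o-1)+\alpha_2(2s_j-1),$$
with $\alpha_2=0$ for a simple test. Let $y:=y_j^{t'}$. The device selects one of the non-zero terms, with probabilities fixed in the proof of Proposition 5.1.

For the first term, $j$ plays $y$ if $\alpha_0>0$, and $1-y$ otherwise. For a term $\alpha(2e-1)$, with $e=o$ or $e=s_j$, the following *product talk* is played. Here $z,z'$ are fair public coins, $z'$ is tossed after step 2, and $\oplus$ is addition modulo $2$.

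1. Player $j$ copies $e$, from the last round of his announcement if $e=o$, and from his closing round if $e=s_j$.
2. Player $j$ plays the simple test $y\oplus z$.
3. Player $i$ announces the simple test $(y_i^1y_i^2)\oplus z'$, whose source is the two preceding rounds.
4. Player $j$ makes a guess about this test, drawn from a lottery that pays
$$\Psi\,\Xi+\operatorname{sgn}(\alpha)(-1)^z(2a_j^1-1)(2a_j^2-1).$$

By Propositions 4.1 and 4.2, the payments in (b) and in step 4 are functions of $\hat b$. For step 4, note that the test has degree two and that the last product depends only on the type.

The strategy $\sigma_i$ follows these prescriptions, computed from the player's actual past actions and signals. Where his own deviation leaves a prescription undefined, he plays $0$.

The audit of a copy leads to a test, and the audit of a test leads to a guess. The audit of a guess no longer uses the source of the underlying test. It uses only the guess round, the announcement and possibly one closing round. Consequently, all prescriptions refer to a bounded number of recent rounds, and the schedule is a finite Markov chain. We call its states *modes*. From every mode, a reset occurs within a bounded time with a probability that stays bounded away from zero as $\eta\to0$. Hence the time $\tau$ to the next reset has exponential tails, uniformly for small $\eta\ge0$.

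### 5.2. Values and review probabilities

By the *value* to $i$ we mean the conditional expectation of the undiscounted sum of $u_i-\bar v_i$ up to the next reset. For $k=1,\dots,K+1$, set
$$B_k:=(1+g)M+(K+1-k)\epsilon n,\qquad V_{i,k}(s):=c_i+sB_k,$$
$$c_i:=M\Bigl(\frac{l\,q_j(0,0)}{\Delta_j}+\frac{l}{2\Delta_i}-2\bar v_i\Bigr),\qquad \rho_i:=\frac{l}{B_1\Delta_j}.$$
Note that $\rho_i=O(1/K)$. The *nominal value* is computed with $\eta=0$, stopping at the beginning of the next block, if there is one before the reset. If that block has number $k$, the terminal payoff is $V_{i,k}(s_j)$.

Consider a round of a talk, together with its possible compensation. If $i$ speaks and plays $a$, its contribution to the nominal value is
$$-la-\bar v_i+\rho_i\bigl(c_i-2\bar v_i+B_1q_j(0,a)\bigr),\tag{5.1}$$
which does not depend on $a$. If $i$ listens, the contribution is
$$u_i(a_i,a_j)-\bar v_i+\rho_j\bigl(c_i-2\bar v_i+B_1/2\bigr).\tag{5.2}$$
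Playing $1$ in an idle round costs $l$ and does not change the law of the opponent's opening bit. Therefore, for any behaviour of $i$, the nominal value of the rest of a talk is at most
$$\text{const}+\mathbb E\sum_{t:\ j\text{ speaks}}\bigl((1+g)a_j^t-\min(g,l)\,a_i^t\bigr).\tag{5.3}$$
The sum runs over the remaining rounds that are played, and the constant depends only on the mode. Equality holds if $i$ plays $0$ whenever he listens or is idle.

**Proposition 5.1.** *Suppose that $i$ plays $a$ at a decision and obeys afterwards. Given all data before the decision, the expected nominal value to $i$ of its audit equals $\lambda'(2a-1)D$ plus a term independent of $a$. The constant $\lambda'>0$ depends only on the mode.*

*Proof.* For (a) and (b), this follows from (5.3), (4.3) and the first part of (4.1).

In a product talk, the first bit of $j$ does not depend on $y$, and the second has mean $\frac12$. By Proposition 4.1, $\mathbb E[\Psi\Xi]=m/2$ whatever these two bits are. The other part of the payment equals $\operatorname{sgn}(\alpha)(2e-1)(2y-1)$. So, up to terms independent of $y$, each talk in (c) is worth a positive multiple of $2y-1$ times the corresponding term of $D$. We select the talks with probabilities inversely proportional to these multiples. The audit is then worth a positive multiple of $(2y-1)D$, and the mean of $2y-1$ increases by $2\Delta_j$ when $a$ changes from $0$ to $1$. ∎

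Let $P_i$ be the probability that no audit interrupts a block once $i$ has opened. It equals $(1-\eta^H)^2$ if he opens first, and $1-\eta^H$ otherwise.

**Proposition 5.2.** *For large $M$, then large $K$, and all small $\eta\ge0$, there are review probabilities, continuous at $\eta=0$, with the following properties.*

1. *Condition on the opening bits $s_1,s_2$ of block $k$, on the absence of an audit of them, and on the signal $y_i^{t_j}$. If both players obey afterwards, the value to $i$ from the beginning of the block is*
$$V_{i,k}(s_j)+l\,s_i\,(P_i^{-1}-1).\tag{5.4}$$
2. *For $\eta=0$, the nominal value of what follows block $k$ depends only on the data of $j$, and differs from $V_{i,k+1}(s_j)+x_i(s_j,N_j)$ by less than $\gamma/4$.*

*Proof.* Let $x_0:=\frac12\min_{i,s,\nu}|x_i(s,\nu)|$. Start by giving the review $(s,I_i,\nu)$ of $j$ the probability $(|x_i(s,\nu)|-x_0)/B_{k+1}$, and each review $(s,I_i\cup\{t_j\},\nu)$ the probability $x_0/B_{k+1}$. For large $M$, the probabilities of all reviews sum to less than $\frac12$. Player $j$ then switches his state with probability $|x_i(s_j,N_j)|/B_{k+1}$. His next bit $s_j'$ therefore satisfies
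$$\mathbb E\bigl[V_{i,k+1}(s_j')\mid s_j,N_j\bigr]=V_{i,k+1}(s_j)+x_i(s_j,N_j).$$
By Proposition 3.1, this gives the value $V_{i,k}(s_j)$ if the continuation is worth exactly $V_{i,k+1}(s_j')$. Conditioning on $y_i^{t_j}$ changes nothing, since $t_j\notin I_i$.

Now use (5.4) as a terminal payoff for every later block whose openings are not audited. The resulting continuation value after the draw of a review depends only on that draw and on the data of the current block. It does not involve any review probabilities. It equals $V_{i,k+1}(s_j')+O(\eta)$ for $k<K$. For $k=K$, equations (5.1) and (5.2) and the choice of $c_i$ give $V_{i,K+1}(s_j')+O(1/K)+O(\eta)$.

For each $k$ and each order of the openings, requirement (5.4) is thus a system of sixteen affine equations in the review probabilities, indexed by $(i,s_j,s_i,y_i^{t_j})$. Write $y:=y_j^{t_j}$. The switching probability of $j$ is a function of $N_j$ plus a function of $N_j+y$. Since
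$$y=(N_j+y)-N_j,\qquad 2N_jy=(N_j+y)^2-N_j^2-y,$$
we may perturb it, in each state, by any small combination of $1,N_j,y,N_jy$. This gives sixteen unknowns.

Without the error terms, the system splits into four blocks indexed by $(i,s_j)$. Up to the factor $\pm B_{k+1}$, each block is the tensor product of
$$\bigl(1,\ \mathbb E[N_j\mid s_i,s_j]\bigr)_{s_i=0,1}\qquad\text{and}\qquad\bigl(1,\ p_j(s_j,0;y_i)\bigr)_{y_i=0,1}.$$
Both matrices are invertible. So the system has a small solution when the errors are small, and the probabilities remain positive. For $k=K$ the unperturbed system does not depend on $K$. We may therefore take first $K$ large, which also gives property 2, and then $\eta$ small.

The true values and the numbers (5.4) satisfy the same recursion from one block to the next. Since a reset occurs almost surely, they coincide. ∎

### 5.3. Beliefs and incentives

Call a history of $i$ *admissible* if he has obeyed in all rounds except possibly at his own decisions. Player $j$ is assumed to follow $\sigma_j$.

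Fix $L$ larger than the length of an epoch plus that of ten talks. Let $\mathcal G$ consist of the history of $i$ together with the history of $j$ up to $L$ rounds ago. Given $\mathcal G$, the law of the last $L$ signals of $j$ is proportional to
$$\prod_t\pi(y_1^t,y_2^t\mid a^t),\tag{5.5}$$
where $a_j^t$ is computed from his earlier signals. This law does not involve $\eta$. Both this law and the continuation problem depend only on the modes and the data of the last $2L$ rounds. Hence there are only finitely many *configurations* to check.

**Proposition 5.3.** *Let $m$ be large enough, depending only on $\pi$ and $n$. At every admissible history at which $i$ makes a decision, with prescribed bit $a^\circ$, we have*
$$(2a^\circ-1)\,\mathbb E[D\mid\mathcal G]>0 .$$

*Proof.* By construction, no round belongs to the sources of two tests that are both played. The signal of $j$ in round $t$ can affect his actions only through

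- (i) a test of his own whose source contains $t$;
- (ii) his guess about a test of $i$ whose source contains $t$;
- (iii) his guess following an announcement of $i$ which contains $t$.

By (5.5), signals that have not yet been used are, given all the others, independent with parameters $p_j(a_j^t,a_i^t;y_i^t)$.

We first bound the effect of (iii) on the last signal $y_j^t$ of an announcement. Fix all signals of $j$ outside the announcement. His guess is a monotone function of the count $r$. It is played in a single round, so it contributes to (5.5) one factor, which lies between $\min\pi$ and $1$. Sum over the other $m-1$ signals of the announcement. Changing $y_j^t$ changes the guess only if their sum takes one particular value. Under the product law this has probability $O(m^{-1/2})$, because at least $(m-1)/4$ of these signals share the same parameter. Thus (iii) multiplies the odds of $y_j^t=1$ by $1+O(m^{-1/2})$.

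*Test.* The signals of $j$ in the source are unused. Indeed, the source contains no announcement round of $i$, and the guess in (ii) lies in the future. The claim follows from Proposition 4.1.

*Copy of round $t$.* No test with $t$ in its source has been played. In particular, after a block the copy precedes the opponent's review. So $y_j^t$ is either unused or used only through (iii). By (4.1), $(2a^\circ-1)\mathbb E[D\mid\mathcal G]\ge\frac12-O(m^{-1/2})$.

*Guess about a test of $j$.* The signals that $j$ received during his own announcement are unused, and we sum them out. Fix his other signals outside the source. They determine whether $A$ holds. If the source signals were used only through the test, then (5.5) shows that on $A$ the conditional probability of $o=1$ is exactly $\hat b$.

The only exception is a test from audit (a) whose source contains the last round of an earlier announcement of $i$. Summing over the other signals of that announcement, we find that the logit of this probability is within $O(m^{-1/2})$ of $\operatorname{logit}\hat b$. For large $m$ the error is below $\gamma_0$. By Proposition 4.2, the probability lies on the same side of $\theta$ as $\hat b$.

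It remains to check that $\mathbb P(A\mid\mathcal G)>0$ for a review. The state of $j$ is determined by the signal that gave his first opening bit and by his counts earlier in the epoch. All these signals lie in the last $L$ rounds. Either first bit is possible, and the counts may all avoid the selected values $\nu$. By full support, both states have positive probability. ∎

**Proposition 5.4.** *For all small $\eta>0$ there is $\kappa>0$ such that, at every admissible history, every continuation that begins by disobeying lowers the value, conditional on $\mathcal G$, by at least $2\kappa$.*

*Proof.* **Step 1: moves other than decisions.** First evaluate the future with $\eta=0$.

By (5.3), no behaviour in a final talk yields more than the nominal value of obedience. By Propositions 3.1 and 5.2, the same holds in a block, and leaving the two prescribed sequences loses at least $\gamma/2$. Iterating up to the reset, no strategy obtains more than $V_{i,k}(s_j)$ from the beginning of block $k$. So nominal values are upper bounds after any deviation, and obedience attains them. We now check that disobedience is strictly worse.

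In a block it loses at least $\gamma/2$, and in an idle round it loses $l$.

Suppose that $i$ disobeys as a listener in a talk. By (5.3), the direct loss is at least $\min(g,l)$. The later bits of $j$ in this talk are unaffected, except for the final guess of a product talk. By (4.4), the gain from that guess is less than $\frac12\min(g,l)$.

Suppose that $i$ disobeys during his announcement. The only later bit of $j$ in this talk is the guess. By (4.1) and (4.3), an action $a$ in an announcement round contributes to (5.3) a positive multiple of $(2a-1)\Psi$ in expectation. The signals of $j$ in the source remain unused until the guess. So Proposition 4.1 applies in every round of the announcement, and $a=o$ is strictly best in each of them.

As $\eta\to0$, the transition probabilities of the modes converge, and $\tau$ has uniformly exponential tails. Hence values converge, uniformly over strategies. Since there are finitely many configurations, the losses remain bounded away from zero for small $\eta>0$.

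**Step 2: one-shot deviations at decisions.** Let $G$ be the value of playing $1$ minus the value of playing $0$, with obedience afterwards.

Consider a decision at position $h$ of a talk. By (5.1) and (5.4), the stage payoff and the compensation together contribute $O(\eta^H)$ to $G$.

The nominal value of the rest of the talk does not depend on the bit. Indeed, the bit affects later bits of the opponent only in steps 1 and 2 of a product talk, and there the coin $z'$ gives each of those later bits mean $\frac12$. Later audits, up to the next uninterrupted block or reset, have total probability $O(\eta^{h+1})$. So the rest of the talk contributes $O(\eta^{h+1})$. Adding the audit of the decision itself, Proposition 5.1 gives
$$G=2\lambda'\eta^h\,\mathbb E[D\mid\mathcal G]+O(\eta^{h+1}).\tag{5.6}$$

Consider next an opening decision. Playing $1$ costs $l$ immediately. If the block is not interrupted, then by (5.4) it raises the subsequent value by $l/P_i$. This holds also when $i$ opens second, because (5.4) is conditional on his signal in the first opening round. The block is uninterrupted with probability $P_i$, so these two effects cancel exactly. If $i$ opens first, neither the opening of $j$ nor its audit depends on his bit. Only his own audit remains, and (5.6) holds with $h=H$.

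By Proposition 5.3 and finiteness, for small $\eta>0$ the prescribed bit is strictly better in every configuration.

**Step 3: arbitrary deviations.** Fix such an $\eta$, and let $2\kappa$ be the smallest of the losses found in Steps 1 and 2. If the initial disobedience is not at a decision, Step 1 applies directly.

Otherwise, modify the continuation so that it obeys forever from the first time it would disobey outside a decision. By Step 1, this does not lower its value. The modified strategy visits only admissible histories. Since $\mathbb E\tau<\infty$, its loss is the expected sum of its one-shot losses. These are all non-negative, and the first is at least $2\kappa$. ∎

We can now state the main result.

**Theorem 5.5.** *Assume (A.1) and (A.2). Let $v$ be feasible with $v_1,v_2>0$, and let $\varepsilon>0$. There is a neighbourhood $\mathcal U$ of $\pi^0$ such that, for every generic $\pi\in\mathcal U$, there exist a pure profile $\sigma$ and $\kappa>0$ with the following property. Whenever*
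$$\delta_1,\delta_2\in(1-\kappa,1),\qquad \|u'-u\|<\kappa,\qquad \|\pi'-\pi\|<\kappa,$$
*the profile $\sigma$ is $\kappa$-strict in the game $(u',\pi',\delta_1,\delta_2)$, and each player's normalized discounted payoff is within $\varepsilon$ of $v_i$.*

*Proof.* Carry out the construction with $\epsilon\le\varepsilon/5$. The conditional expectation of
$$\sum_{t<\tau}\delta_i^t\bigl(u_i'(a^t)-\bar v_i\bigr)$$
is continuous in $(\delta_i,u',\pi')$ at $(1,u,\pi)$, uniformly over configurations and continuation strategies. This follows from (5.5), the finiteness of the set of configurations, and the exponential tails of $\tau$. So Proposition 5.4 holds for nearby parameters with the loss $\kappa$. The subtraction of $\bar v_i$ does not affect comparisons, because $\tau$ does not depend on play.

After a reset, $\sigma_j$ ignores the past. Obedience is therefore optimal between any two later resets, whatever happened before. The loss cannot be recovered, and $\sigma$ is $\kappa$-strict.

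The periods between resets are independent and identically distributed. Hence, as $(\delta_i,u',\pi')\to(1,u,\pi)$, the normalized payoff of $i$ tends to
$$\bar v_i+\frac{c_i-2\bar v_i+B_1/2+O(\eta)}{\mathbb E\tau},$$
where $\tau$ is counted from a reset. Here $B_1=(1+g)M+\epsilon nK$ and $\mathbb E\tau\ge nK(1-\eta^H)^{2K}$. For large $K$ and small $\eta$, the fraction has modulus less than $\epsilon$. Since $|\bar v_i-v_i|<3\epsilon$, the claim follows after decreasing $\kappa$. ∎

**Corollary 5.6.** *Assume (A.1) and (A.2), and let $\varepsilon>0$. Some neighbourhood of $\pi^0$ contains an open dense subset of full measure on which the following holds. Every feasible payoff $v\ge0$ is approximated within $\varepsilon$, for all large discount factors, by a single pure profile which is $\kappa$-strict for some $\kappa>0$ independent of the discount factors.*

*Proof.* Since $(1,1)$ is feasible, the set of feasible $v\ge0$ has a finite $\varepsilon/2$-net consisting of strictly positive points. Apply Theorem 5.5 to each of them and intersect the neighbourhoods. The conclusion holds near every generic point of the intersection, and the generic points have full measure. ∎

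**Remark 5.7 (Scope of the result).** The theorem concerns the prisoner's dilemma with binary signals, weak correlation and a public device. The profile and the constant $\kappa$ depend on $\pi$. Strictness is proved at all consistent histories. After a player's own deviation, his best continuation may depend on his discount factor. So the Blackwell property is obtained for Nash equilibrium, and we do not claim that one sequential completion works for all discount factors. Appendix A shows that the anti-folk theorem holds for this same notion, with the same public device.

## 6. Examples

**Example 6.1 (Discontinuity at conditional independence).** Let the signals be independent under $\pi^0$, with $q_i^0(a_i,1)=0.51$ and $q_i^0(a_i,0)=0.49$. Let $g,l>0$ be arbitrary. By Proposition A.1, a profile that is an equilibrium for all large discount factors gives the payoff $(0,0)$.

By Theorem 5.5, for almost every $\pi$ close enough to $\pi^0$, there is a pure profile that is strict for all large discount factors and gives each player more than $0.99$. Under such $\pi$, each signal is wrong in about $49\%$ of the rounds, and the two signals disagree in about half of them.

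**Example 6.2 (Size of the scores).** With $\pi^0$ as above and a small $\chi\ne0$, let
$$\pi(y_1,y_2\mid a)=\pi^0(y_1,y_2\mid a)+(-1)^{y_1+y_2}\chi .$$
This structure is not generic, but it makes the quantities of Section 4 explicit. We have
$$p_j(a_j,a_i;1)=q_j+\frac{\chi}{q_i},\qquad p_j(a_j,a_i;0)=q_j-\frac{\chi}{1-q_i}.$$
The denominator in (4.2) is thus $\chi/0.2499$. If $i$ takes the reference action, the conditional mean of $\psi$ is $y_i$. If he takes the other action, it is
$$y_i\pm\frac{0.02\cdot0.2499}{\chi}.$$
This large shift lets the score of a review separate the two states in Proposition 4.1. It is also the reason why the construction degenerates as $\chi\to0$.

## Appendix A. The anti-folk theorem under conditional independence

For completeness, we prove the negative result for the equilibrium notion used in this paper. The proof combines the unravelling argument of [17] with the power series argument of [5].

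**Proposition A.1.** *Assume (A.1). If a behaviour strategy profile is a Nash equilibrium under $\pi^0$ for all common discount factors in an open interval, then both players defect in every round almost surely.*

*Proof.* We show by induction that equilibrium actions are almost surely functions of the public history. Suppose that this holds before round $t$. By (A.1), the private histories at $t$ are independent given the public history. So all private histories of $i$ with the same public part face the same continuation problem.

Fix a countable dense set of discount factors in the interval. For almost every public history, every continuation used with positive probability is optimal for all of them. If both actions were used at such a public history, two continuations beginning with different actions would have equal payoffs on this dense set. These payoffs are power series in the discount factor, so their constant terms would agree. This contradicts the strict dominance of defection and completes the induction.

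By full support, the opponent's play is then unaffected by any deviation. Hence defection is the unique best reply in every round. ∎
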